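\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\ol}{\overline}
\newcommand{\SFH}{\mathit{SFH}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\CF}{\mathit{CF}}
\newcommand{\HFK}{\mathit{HFK}}
\newcommand{\EH}{\mathit{EH}}
\newcommand{\spinc}{\mathrm{Spin}^c}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\bc}{\mathbf{c}}

\begin{document}

\title[Functoriality under arbitrary cobordisms]{Functoriality of the $\EH$ class and the LOSS invariant under arbitrary symplectic and Lagrangian cobordisms}
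\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $\EH$ class in sutured Floer homology is natural under strong symplectic cobordisms. It follows that the $\EH$ class of a Legendrian knot is functorial under every Lagrangian concordance in a Liouville cobordism, regular or not, and that the LOSS and transverse invariants are functorial under Lagrangian and symplectic cobordisms of any genus. For closed manifolds, we answer a question of Hedden and Tovstopyat-Nelip.
\end{abstract}

\maketitle

\section{Introduction}

Sutured Floer homology, due to Juh\'asz~\cite{Ju1, Ju4}, associates an $\FF_2$-vector space $\SFH(M,\gamma)$ to a balanced sutured manifold and a linear map to a sutured cobordism. If $\xi$ is a contact structure on $M$ and $\partial M$ is convex with dividing set~$\gamma$, Honda, Kazez, and Mati\'c~\cite{HKM1} define a class $\EH(\xi) \in \SFH(-M,-\gamma)$. For the complement of a Darboux ball in a closed manifold, this is the contact class $c(\xi)$ of Ozsv\'ath and Szab\'o~\cite{OS2}. For the complement $M_\Lambda$ of a standard neighborhood $N(\Lambda)$ of a Legendrian knot, it is the invariant $\EH(\Lambda)$ studied by Stipsicz and V\'ertesi~\cite{SV}. From now on, we leave the sutures out of the notation.

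A Lagrangian concordance $L$ from $\Lambda_-$ to $\Lambda_+$ has a neighborhood modeled on a piece of the symplectization of $N(\Lambda_-)$. Its complement is a sutured cobordism $W(L)$ from $M_{\Lambda_-}$ to $M_{\Lambda_+}$. Golla and Juh\'asz~\cite[Theorem~1.2]{GJ} proved that the reverse of $W(L)$ preserves the $\EH$ class when the ambient cobordism is Weinstein and $L$ is regular, and asked whether regularity is needed. Dimitroglou Rizell and Golovko~\cite{DG1, DG2} have since constructed concordances that are not regular. Our first result removes both hypotheses.

\begin{thm}\label{thm:concordance}
Let $L$ be a Lagrangian concordance from $\Lambda_-$ to $\Lambda_+$ in a Liouville cobordism from $(Y_-,\xi_-)$ to $(Y_+,\xi_+)$. Then
\[
F_{\ol{W(L)}} \colon \SFH(-M_{\Lambda_+}) \to \SFH(-M_{\Lambda_-})
\]
takes $\EH(\Lambda_+)$ to $\EH(\Lambda_-)$.
\end{thm}

In the language of~\cite{GJ}, this is the knot cobordism map of the concordance $L'$ dual to $L$, with the decoration traced out by the dividing curves. Other decorations of $L'$ are also allowed in~\cite{GJ}. They change the map by a power of the basepoint moving automorphism, whose effect on $\EH(\Lambda_-)$ is a question not involving $L$, and we make no claim about it.

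Theorem~\ref{thm:concordance} is a special case of our main result. A strong symplectic cobordism $(W,\omega)$ between contact manifolds with convex boundary comes with a primitive $\lambda$ of $\omega$ near $\partial W$; see Definition~\ref{def:strong}. It has a canonical $\spinc$ structure $\ft_\omega$ and a class $[\omega,\lambda] \in H^2(W,\partial W;\R)$. The \emph{energy} of $\ft \in \spinc(W)$ is
\[
E(\ft) := \big\langle (\ft - \ft_\omega) \cup [\omega,\lambda], [W] \big\rangle .
\]
It vanishes identically if $W$ is Liouville.

\begin{thm}\label{thm:main}
Let $(W,\omega)$ be a strong cobordism from $(M_-,\xi_-)$ to $(M_+,\xi_+)$, which are connected and have convex boundary. If $E(\ft) \le 0$, then
\[
F_{\ol W, \ft}\big(\EH(\xi_+)\big) =
\begin{cases} \EH(\xi_-) & \text{if } \ft = \ft_\omega, \\ 0 & \text{otherwise.} \end{cases}
\]
In particular, $F_{\ol W}(\EH(\xi_+)) = \EH(\xi_-)$ if $W$ is Liouville.
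\end{thm}

The Weinstein case is due to Juh\'asz~\cite[Theorem~11.24]{Ju4}. The condition on the energy cannot be dropped: in the blow-up of a product, the $\spinc$ structure obtained from $\ft_\omega$ by adding the exceptional class induces the identity.

\begin{cor}\label{cor:closed}
Let $(X,\omega)$ be a strong cobordism between closed connected contact $3$-manifolds. Then $\widehat F_{\ol X,\ft_\omega}(c(\xi_+)) = c(\xi_-)$, and $\widehat F_{\ol X,\ft}(c(\xi_+)) = 0$ for every other $\ft$ with $E(\ft) \le 0$. This holds for any path in $X$ joining the basepoints.
\end{cor}

Hedden and Tovstopyat-Nelip~\cite{HT} established this for Stein cobordisms and asked about strong ones \cite[Question~1.4]{HT}; Iida~\cite{Ii} recently recorded the question as open. In monopole Floer homology, naturality under strong cobordisms is due to Echeverria~\cite{Ec}, and Baldwin and Sivek~\cite{BS1} treated Lagrangian concordances. Their results give the corresponding implications between the vanishing of Heegaard Floer invariants; see~\cite{BS2}. They do not determine the maps above, since the isomorphisms between the two theories are not known to respect cobordisms.

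For a null-homologous Legendrian knot, Lisca, Ozsv\'ath, Stipsicz, and Szab\'o~\cite{LOSS} defined classes $\fL^\circ(\Lambda) \in \HFK^\circ(-Y,\Lambda)$ for $\circ \in \{\wedge,-\}$. The invariant $\fT^\circ(K)$ of a transverse knot is $\fL^\circ$ of a Legendrian approximation. Baldwin, Vela-Vick, and V\'ertesi~\cite[p.~926]{BVV} conjectured that $\fL^\circ$ is functorial under Lagrangian cobordisms. We prove this for the link cobordism maps of Juh\'asz~\cite{Ju4} and Zemke~\cite{Ze}. As in~\cite{JMZ}, the differential of $\HFK^-$ avoids the basepoint $w$.

\begin{thm}\label{thm:LOSS}
Let $S$ be a connected symplectic cobordism, of any genus, between null-homologous transverse knots $K_-$ and $K_+$ in a Liouville cobordism $X$. Give $S$ any decoration whose $w$-region is a strip joining $K_-$ to $K_+$. Then
\[
F^\circ_{\ol{(X,S)}}\big(\fT^\circ(K_+)\big) = \fT^\circ(K_-) \quad \text{for } \circ \in \{\wedge,-\}.
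\]
The same holds for $\fL^\circ$ and any connected oriented Lagrangian cobordism in $X$ between null-homologous Legendrian knots.
\end{thm}

This was known for regular concordances~\cite[Theorem~1.3]{GJ} and, by the work of Juh\'asz, Miller, and Zemke~\cite{JMZ}, for positive ascending surfaces in Weinstein cobordisms. As the map on $\HFK^-$ is $\FF_2[U]$-linear, we obtain the following.

\begin{cor}\label{cor:obstruction}
Suppose that there is a connected oriented Lagrangian cobordism from $\Lambda_-$ to $\Lambda_+$ as in Theorem~\ref{thm:LOSS}. If $\widehat\fL(\Lambda_+) = 0$, then $\widehat\fL(\Lambda_-) = 0$. If $\fL^-(\Lambda_+)$ is divisible by $U^m$, then so is $\fL^-(\Lambda_-)$.
\end{cor}

In $(S^3,\xi_{\mathrm{std}})$, these classes agree with the computable GRID invariants~\cite{BVV}. Baldwin, Lidman, and Wong~\cite{BLW} showed that the latter obstruct decomposable cobordisms. For connected cobordisms between knots, Corollary~\ref{cor:obstruction} removes the word ``decomposable'' from their result.

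We now outline the proof of Theorem~\ref{thm:main}. In Section~\ref{sec:closure}, we embed $\SFH(-M_-)$ into the homology of a transverse knot complement. In Section~\ref{sec:surfaces}, Donaldson's method produces a symplectic surface in the closed-up cobordism whose negative boundary is the binding of an open book. The cobordism map then factors through a one-dimensional summand of the homology of a fibered link complement, so it remains to decide whether a single element is zero. We do so in Section~\ref{sec:proofs} by replacing the normal disks of the surface with surfaces of high genus, which makes the negative end fillable. The use of this summand goes back to the definition of $c(\xi)$ in~\cite{OS2} and to Vela-Vick~\cite{VV}. We work over $\FF_2$ throughout and do not treat weak cobordisms.

\section{Background}\label{sec:background}

\subsection{Symplectic and Lagrangian cobordisms}

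\begin{defn}\label{def:strong}
Let $(M_\pm,\xi_\pm)$ be compact connected contact 3-manifolds, both closed or both with convex boundary. A \emph{strong cobordism} from $M_-$ to $M_+$ is a compact connected symplectic 4-manifold $(W,\omega)$ with $\partial W = -M_- \cup Z \cup M_+$ and corners along $\partial Z$, together with a primitive $\lambda$ of $\omega$ near $\partial W$, such that
\begin{enumerate}
\item $\ker(\lambda|_{M_\pm}) = \xi_\pm$,
\item the Liouville field $v$ points inwards along $M_-$ and outwards along $M_+$, and
\item $v$ is tangent to $Z$, and each flow line in $Z$ runs from $M_-$ to $M_+$.
\end{enumerate}
It is \emph{Liouville} if $\lambda$ extends to a primitive on $W$.
\end{defn}

The class $[\omega,\lambda]$ is represented by $\omega - d(\beta\lambda)$, where $\beta$ is a cutoff function equal to $1$ near $\partial W$. We will often use \emph{excision}: if $W = W_0 \cup W_1$ and $\lambda$ extends to a primitive over $W_0$, then $E(\ft)$ can be computed on $W_1$ from $\ft|_{W_1}$.

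Near $Z$, the cobordism lies between two graphs in a symplectization. So, if a contact manifold $(M_0,\zeta)$ is glued to $\partial M_\pm$, we can extend $W$ by a piece $I \times M_0$ of the symplectization of $M_0$. We call such a piece \emph{vertical}. By attaching symplectization collars to the ends, we may also prescribe the contact forms on $M_\pm$, up to constant factors.

We write $X$ for a strong cobordism with closed ends $Y_\pm$. Lagrangian cobordisms in $X$ are required to be tangent to $v$ near $\partial X$, and a \emph{concordance} is an annulus.

\begin{lem}\label{lem:vertical}
Let $\Gamma \subset X$ be a Lagrangian concordance, or an arc from $Y_-$ to $Y_+$ tangent to $v$ near its ends. Then $\lambda$ extends to a primitive near $\Gamma$ such that $\Gamma$ has a vertical neighborhood. If $X$ is Liouville, this primitive can be chosen to extend over $X$.
\end{lem}

\begin{proof}
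Both $\omega|_\Gamma$ and $\lambda|_{\partial\Gamma}$ vanish, so $\lambda$ extends near $\Gamma$; in the Liouville case, take a global primitive. The closed form $\lambda|_\Gamma$ vanishes near $\partial\Gamma$, and hence is $df$ for some $f$ that is locally constant there. Extend $f$ to be locally constant near $\partial X$, and subtract $df$ from $\lambda$. Now choose a vector field $\partial_t$ on $\Gamma$ that equals $v$ near the ends and flows from $Y_-$ to $Y_+$. Along $\Gamma$, the form $\iota_{\partial_t}\omega - \lambda$ annihilates $T\Gamma$, so it equals $dg$ for a function $g$ vanishing on $\Gamma$ and near $\partial X$. The Liouville field of $\lambda + dg$ restricts to $\partial_t$, and nearby flow lines form the required neighborhood.
\end{proof}

A \emph{symplectic cobordism} between positively transverse links $B_\pm \subset Y_\pm$ is a symplectic surface $S \subset X$, transverse to $\partial X$, with $\partial S = -B_- \sqcup B_+$. In a collar, $S$ is the trace of an isotopy $\gamma_t$ of transverse links. Replacing $\gamma_t$ by $\gamma_{b(t)}$ with $0 \le b' \le 1$ keeps it symplectic. So we may assume, after attaching collars, that $S$ is tangent to $v$ near $\partial X$.

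If each component of $S$ meets $Y_+$, then any framing of $B_-$ extends to a normal framing of $S$. For suitable contact forms on $Y_\pm$, the symplectic neighborhood theorem gives a \emph{standard tube} $S \times D$ inducing this framing. Here $D$ is a small disk with the form $\lambda_D = r^2 d\varphi/2$, we have $\omega = \omega|_S + d\lambda_D$ on the tube, and $\lambda = \lambda|_S + \lambda_D$ near $\partial X$.

Let $B$ be a transverse link with framing $\nu$. For large $n$, a convex perturbation of a thin torus around each component has two dividing curves of slope $\nu - n$. These tori bound a standard neighborhood of the \emph{Legendrian approximation} of $B$ with contact framing $\nu-n$. Increasing $n$ amounts to negative stabilization.

\subsection{Sutured Floer homology}

A cobordism $W$ with a product structure $Z \cong I \times \partial M_-$ is called \emph{special}; in Definition~\ref{def:strong}, the flow provides such a structure. Its reverse induces a map $F_{\ol W} \colon \SFH(-M_+) \to \SFH(-M_-)$, composed of 4-dimensional handle maps~\cite{Ju4}. This is a sum of maps $F_{\ol W,\fu}$ over relative $\spinc$ structures $\fu$, which form an affine space over $H^2(W,Z)$. For $\ft \in \spinc(W)$, we let $F_{\ol W,\ft}$ be the sum over all $\fu$ inducing $\ft$.

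Gluing $(M_0,\zeta)$ to $M$ induces a map $\Phi_\zeta \colon \SFH(-M) \to \SFH(-(M \cup M_0))$. These maps preserve $\EH$ classes and compose as expected~\cite{HKM2, JZ}. If $M \cup M_0$ is closed, a Darboux ball is understood to be removed, and the target is $\widehat\HF$. We use the description of $\Phi_\zeta$ by contact handles due to Juh\'asz and Zemke~\cite{JZ}. A contact 1-handle adds a band to the boundary of the Heegaard surface $\Sigma$ and induces an isomorphism. A contact 2-handle attached along a curve $\ell$ adds a band, and curves $\alpha'$ and $\beta'$ that cross once in the band, at a point $c$. They continue into $\Sigma$ along any arcs representing $\ell \cap R_-$ and $\ell \cap R_+$, respectively. The map is $\x \mapsto \x \times c$.

A relative $\spinc$ structure on $W$ extends to $W^* = W \cup (I \times M_0)$ by pulling back that of $\zeta$.

\begin{lem}\label{lem:commute}
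For each relative $\spinc$ structure $\fu^*$ on $W^*$, we have
\[
F_{\ol{W^*},\fu^*} \circ \Phi_\zeta = \Phi_\zeta \circ \sum_{\fu \text{ extending to } \fu^*} F_{\ol W,\fu}.
\]
\end{lem}

\begin{proof}
After summing over $\fu^*$, this is \cite[Proposition~11.5]{Ju4}; see also~\cite{JZ}. The triangle counts in~\cite{JZ} match each triangle in the diagram for $W$ with its union with standard triangles in the contact handles. This takes the $\spinc$ structure of a triangle to its extension, which gives the refinement.
\end{proof}

The next lemma is a variant of the main construction of~\cite{SV}.

\begin{lem}\label{lem:psi}
There is a map $\psi \colon \SFH(-M_\Lambda) \to \HFK^\circ(-Y,\Lambda)$ that takes $\EH(\Lambda)$ to $\fL^\circ(\Lambda)$ and commutes with the maps of $4$-dimensional handles attached along $M_\Lambda$.
\end{lem}

\begin{proof}
Attach a contact 2-handle along a meridian of $\Lambda$. This gives a diagram of $Y$, whose boundary we collapse to a basepoint $w$. Inside the band, $\alpha'$ and $\beta'$ bound two thin strips that meet at $c$. Placing $z$ in one of these gives a diagram of $\Lambda$; the orientation of $\Lambda$ determines which. Set $\psi(\x) = \x \times c$.

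The other two quadrants at $c$ contain $w$. So a positive disk leaving $\x \times c$ and avoiding $w$ has multiplicity zero in both strips. Likewise, a positive triangle with input $\x \times c$ meets the band only in a small triangle, and we put $z$ outside of it. Thus all the disks and triangles counted in~\cite{JZ} miss $z$. The same counts therefore show that $\psi$ is a chain map and commutes with changes of diagram and handle maps.

Finally, put $\Lambda$ on a page of an open book, and use the partial open book of $M_\Lambda$ obtained by deleting a neighborhood of $\Lambda$ from the domain of the monodromy~\cite{HKM1, SV}. The 2-handle restores the basis arc dual to $\Lambda$. We obtain the diagram and the generator that define $\fL^\circ(\Lambda)$ in~\cite{LOSS}.
\end{proof}

Let $B$ be the binding of an open book with page $P$, and let $n \ge 1$. Let $M$ be the complement of $B$, with two sutures on each boundary torus whose slope is the page framing minus $n$. Relative Chern classes on $M$ are taken with respect to the trivialization $\tau$ given by the direction of the sutures. If $M = M_\Lambda$, this is homotopic to the one given by the tangent field of $\Lambda$.

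\begin{lem}\label{lem:fibered}
The group $\SFH(-M,\fs)$ vanishes if $\langle c_1(\fs,\tau),[P]\rangle < \chi(P) - n|B|$. The sum of the groups for which equality holds is one-dimensional.
\end{lem}

\begin{proof}
In the notation of \cite[Section~3]{Ju2}, we have $I(P) = -n|B|$. Also $r(P,\tau) = 0$, because the normal of $P$ can be taken to have a constant nonzero component along $\tau$ on each torus. So $c(P,\tau) = \chi(P) - n|B|$. The vanishing is the adjunction inequality \cite[Theorem~4.1]{Ju3}. By \cite[Theorem~1.3 and Lemma~3.10]{Ju2}, the extremal summand is the homology of the manifold obtained by decomposing along $P$, which is a product.
\end{proof}

Write $\iota \colon \widehat\HF \to \HF^+$ for the natural map, $c^+(\xi) = \iota(c(\xi))$, and $\vartheta$ for the nonzero element of lowest degree in $\HF^+(-S^3)$. The following is essentially contained in the work of Plamenevskaya~\cite{Pl} and Ghiggini~\cite{Gh}.

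\begin{lem}\label{lem:filling}
Let $(V,\omega)$ be a connected strong filling of $(Y,\xi)$, with a ball removed, and let $E(\ft) \le 0$. Then $F^+_{\ol V,\ft}(c^+(\xi))$ is $\vartheta$ if $\ft = \ft_\omega$ and zero otherwise.
\end{lem}

\begin{proof}
Attach Weinstein 2-handles, forming a cobordism $V_1$ to a rational homology sphere $(Y_1,\xi_1)$. Then attach Eliashberg's cap $V_2$ \cite{El}, with $b_2^+(V_2)>1$. In the canonical $\spinc$ structures, the mixed map of $V_2$ takes the generator of $\HF^-(S^3)$ to $c^+(\xi_1)$, and the map of $V_1$ takes this to $c^+(\xi)$; see \cite[Lemma~1]{Pl} and \cite[Section~2]{Gh}.

By the composition law, $F^+_{\ol V,\ft}(c^+(\xi))$ is a sum of mixed invariants of the closed symplectic manifold $V \cup V_1 \cup V_2$. The sum runs over the $\fs$ that restrict to $\ft$ on $V$ and are canonical on $V_1$ and $V_2$. As $\lambda$ extends over $V_1$, each of these satisfies $(\fs - \ft_\omega)\cdot[\omega] = E(\ft) \le 0$. By Ozsv\'ath and Szab\'o \cite[Theorem~1.1]{OS1}, the invariant of $\ft_\omega$ is $1$, and that of any other $\fs$ with $(\fs - \ft_\omega)\cdot[\omega] \le 0$ vanishes.
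\end{proof}

\section{Closures}\label{sec:closure}

Closures of sutured manifolds were introduced by Kronheimer and Mrowka~\cite{KM} and used for contact invariants by Baldwin and Sivek~\cite{BS2}. We need a version that is realized by a gluing map. The injectivity of the map $\Phi_T$ below is indicated in~\cite{HKM2}; we give a direct proof.

\begin{prop}\label{prop:closure}
Let $M$ be a connected balanced sutured manifold. There are a contact manifold $(M_0,\zeta)$ with $M \cup M_0$ closed, and a transverse knot $K$ that is null-homologous in $M_0$, with the following property. For every Legendrian approximation $\Lambda$ of $K$ with sufficiently negative framing, the gluing map
\[
\SFH(-M) \to \SFH\big(-((M \cup M_0) \setminus N(\Lambda))\big)
\]
is injective.
\end{prop}

\begin{proof}
After attaching contact 1-handles, we may assume that $\gamma$ is connected and $R_\pm$ have genus $g \ge 1$. Obtain disjoint subsurfaces $T_\pm \subset \partial M$ by shrinking $R_\pm$ and pushing a finger across $\gamma$. Each is a copy of a surface $T$ of genus $g$ with one boundary component and one boundary-parallel dividing arc. Glue $T_+$ to $T_-$ by attaching $I \times T$ with its invariant contact structure, as in \cite[Theorem~1.3]{HKM2}. The resulting manifold $M_T$ has torus boundary and two sutures, each meeting $\partial T$ once. We first show that the gluing map $\Phi_T \colon \SFH(-M) \to \SFH(-M_T)$ is injective.

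Write $T$ as a disk containing the dividing arc together with $2g$ bands. Then $I \times T$ consists of a contact 1-handle and $2g$ contact 2-handles. An admissible diagram $(\Sigma,\boldsymbol\alpha,\boldsymbol\beta)$ of $M$ extends to a diagram on $\Sigma \cup \Sigma_0$, where $\Sigma_0$ is the union of the $2g+1$ corresponding bands. It has new curves $\alpha_i'$ and $\beta_i'$ for $1 \le i \le 2g$, and $\Phi_T(\x) = \x \times \bc$ for a $2g$-tuple $\bc$ in $\Sigma_0$. The picture in $\Sigma_0$ depends only on $T$.

The surfaces $\Sigma$ and $\Sigma_0$ meet along the feet $p$ and $q$ of the first band. The attaching circle of each 2-handle lies in $R_+$ at one end of the 1-handle and in $R_-$ at the other. So we can label the feet such that $p$ misses all $\alpha$-curves and $q$ misses all $\beta$-curves.

Let $\mathcal D$ be a domain connecting two generators. The difference between their numbers of points in $\Sigma_0$ is, up to sign,
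\[
\partial_\alpha \mathcal D \cdot (p \cup q) = \partial_\alpha \mathcal D \cdot q = \partial \mathcal D \cdot q = 0,
\]
since $\mathcal D$ vanishes at both ends of $q$. Hence the generators with $2g$ points in $\Sigma_0$ span a direct summand $\CF'$ of the chain complex. For such a generator, the points on all the new curves lie in $\Sigma_0$.

The arcs $\alpha_i' \cap \Sigma$ cut $R_-$ into a disk. So we can push a finger out of each side of each of them, along disjoint paths avoiding the $\alpha$-curves, until the tip lies in a region meeting the boundary. Do the same for the arcs $\beta_i' \cap \Sigma$. (This is the device used for admissibility in~\cite{Ju1}.) Suppose that $\mathcal D \ge 0$ connects two generators of $\CF'$. It has no corner on $\alpha_i' \cap \Sigma$, so this arc has a constant coefficient $n_i$ in $\partial \mathcal D$. The multiplicities inside its two fingertips are $n_i$ and $-n_i$, so $n_i = 0$. The same holds for $\beta_i'$.

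It follows that $\mathcal D$ vanishes along $p \cup q$, and is the disjoint union of a domain of $(\Sigma,\boldsymbol\alpha,\boldsymbol\beta)$ and a domain in $\Sigma_0$. Therefore
\[
\CF' \cong \CF(-M) \otimes \CF_0, \qquad \Phi_T(\x) = \x \otimes \bc,
\]
for a complex $\CF_0$ that depends only on $T$. Now apply this to the product sutured manifold $M = I \times T$ with its tight contact structure. Gluing along a boundary-parallel dividing set preserves the non-vanishing of $\EH$ \cite[Theorem~6.2]{HKM1}. So $[\bc] \ne 0$ in $H_*(\CF_0)$, and $\Phi_T$ is injective for every $M$.

The dividing arc on $T$ gives a bypass for $\partial M_T$ \cite{Ho}. Thus $\partial M_T$ has a collar, disjoint from $M$, which is a basic slice whose inner slope is that of $\partial T$. Remove this collar, and glue in the standard neighborhood of a Legendrian knot $\Lambda_0$ whose meridian is the suture of $M_T$. This defines $M_0$, and $\Lambda_0$ bounds a copy of $T$ in it. The collar is one of the two basic slices from the contact framing of $\Lambda_0$ to its meridian. For one orientation of $\Lambda_0$, it is the slice of Stipsicz and V\'ertesi~\cite{SV}, which begins with the layers corresponding to any number of negative stabilizations. Let $K$ be the positive transverse push-off for this orientation. If $\Lambda$ is a negative stabilization of $\Lambda_0$, then $\Phi_T$ factors through the gluing map in the statement. Hence that map is injective.
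\end{proof}

\section{Symplectic surfaces and open books}\label{sec:surfaces}

In this section and in Proposition~\ref{prop:core}, we make the following assumption.
\begin{itemize}
\item[$(*)$] $X$ is a strong cobordism between closed manifolds $(Y_\pm,\xi_\pm)$, and $[\omega,\lambda]$ is integral. It contains a vertical piece $I \times M_0$, and $K \subset M_0$ is a transverse knot bounding a surface $T \subset M_0$.
\end{itemize}
We write $C = I \times K$ and $\partial C = -K_- \sqcup K_+$.

\begin{prop}\label{prop:surface}
After attaching collars to $X$, there is a symplectic cobordism $S = S_1 \sqcup C$ between transverse links $B_-$ and $B_+$ such that
\begin{enumerate}
\item $S_1$ is connected and meets both $Y_-$ and $Y_+$,
\item $B_-$ is the binding of an open book supporting $\xi_-$ whose page $P$ has genus at least $3$, and
\item for some $k>0$ and some $2$-chain $P_+$ in $Y_+$ bounding $B_+$, the cycle $\widehat S = P \cup S \cup -P_+$ is Poincar\'e dual to $k[\omega,\lambda]$.
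\end{enumerate}
\end{prop}

Step~2 below adapts Donaldson's proof of the hyperplane theorem~\cite{Do}, and Step~3 adapts the construction of open books by Giroux and Mohsen~\cite{Gi}.

\begin{proof}
\emph{Step 1: The section.} Choose the contact forms on $Y_\pm$ so that $C$ has a standard tube. Enlarge $X$ to an open manifold $\widetilde X$, and choose a compatible almost complex structure $J$ preserving $\xi_\pm$ and $TC$. There is a Hermitian line bundle with curvature $-2\pi i k\omega$, trivialized near $\partial X$ so that $\nabla = d - 2\pi i k\lambda$. We consider sections satisfying
\begin{equation}\label{eq:bounds}
|\nabla^m s| = O(k^{m/2}) \ \ (m \le 2), \qquad |\nabla^m \bar\partial s| = O(k^{m/2}) \ \ (m \le 1).
\end{equation}
All constants are independent of $k$.

We use Mohsen's relative form~\cite{Mo} of Donaldson's theorem; see also~\cite{IMP}. Given a compact submanifold $\Gamma$ and $\varepsilon > 0$, there is an $\eta>0$ with the following property. For large $k$, one can add to $s$ a section satisfying \eqref{eq:bounds} with constant $\varepsilon$ so that, at each point of $\Gamma$ where $|s| < \eta$, the map $\nabla s|_{T\Gamma}$ has a right inverse of norm at most $(\eta\sqrt k)^{-1}$. If $\Gamma$ is a real hypersurface, $T\Gamma$ may be replaced by $T\Gamma \cap JT\Gamma$.

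This condition is stable under small perturbations. Starting from $s=0$, we can thus arrange it successively for $X$, $Y_\pm$, $C$, and $K_\pm$. (The construction is local, so boundaries cause no difficulty. Formally, extend $X \times \{\mathrm{pt}\}$ to a copy of the double of $X$ in $\widetilde X \times S^2$, and extend $C$ to a closed surface.)

For large $k$, the zero set $S_0 \subset X$ of $s$ is a symplectic cobordism between transverse links $A_\pm$. It meets $C$ transversely and positively, and $|s| \ge \eta$ on $K_\pm$. Since $\nabla s = O(\sqrt k)$, the winding number of $s$ along $K_\pm$ is
\begin{equation}\label{eq:linking}
\mathrm{lk}(A_\pm,K_\pm) = k\int_{K_\pm}\lambda + O(\sqrt k).
\end{equation}
In particular, $A_\pm \ne \emptyset$.

\emph{Step 2: $S_0$ is connected.} Fix a function $\rho$ on $X$ that is locally constant on $\partial X$ and has positive outward derivative there. For a constant $\kappa$, consider
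\[
h = \log|s|^2 + \kappa\sqrt k\,\rho \quad \text{on } X \setminus S_0.
\]
At a critical point of $h|_{\partial X}$, we have $|s| \ge \eta$, so $d\log|s|^2 = O(\sqrt k)$. Choose $\kappa$, independently of $k$, such that $h$ increases outwards at all such points. They then do not affect the homotopy type of the sublevel sets.

Where $|s|<\eta$, we have $|d\log|s|^2| \ge 2\eta\sqrt k/|s|$. Hence $|s|$ is bounded below, independently of $k$, at the interior critical points of $h$. Near these, \eqref{eq:bounds} gives $d(dh \circ J) = 4\pi k\omega + O(\sqrt k)$. So the Hessian of $h$ has negative trace on every complex line. After a small perturbation, $h$ is Morse, with all indices at least $2$. Thus $X$ is obtained from a neighborhood of $S_0$ by attaching cells of dimension at least $2$, and $S_0$ is connected.

\emph{Step 3: The open book.} Let $\alpha = \lambda|_{Y_-}$, with Reeb field $R$. Choose $f \colon Y_- \to \mathbb C$ that vanishes transversely and positively precisely along $K_-$, with $T$ a level set of $\arg f$. We claim that $\Theta = \arg(sf)$ is an open book supporting $\xi_-$, with binding $A_- \cup K_-$.

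Let $(a,b)$ be the pair of functions $(s,\sqrt k f)$, in either order. Their derivatives along $\xi_-$ are $O(\sqrt k)$, and
\[
d\Theta(R) \ge 2\pi k - O(\sqrt k)\big(|a|^{-1} + |b|^{-1}\big).
\]
There are constants $\delta_0, c_0>0$ such that, wherever $|a| \le \delta_0$, we have $|b| > \delta_0$ and the Jacobian of $da|_{\xi_-}$ is at least $c_0k$. Define a bracket by $(dg_1 \wedge dg_2)|_{\xi_-} = \{g_1,g_2\}\,d\alpha|_{\xi_-}$. For a sufficiently small constant $\delta \le \delta_0$, it follows that
\[
\{|a|^2,\Theta\} \ge 2c_0k - O(\delta k) \ge c_0k \quad \text{where } 0<|a| \le \delta.
\]
Let $\beta$ be a non-decreasing function with $\beta(x) = x$ for $x \le \delta^2/2$, and constant for $x \ge \delta^2$. Put $\sigma = \beta(|a|^2)\beta(|b|^2)$. The contact vector field $V_\sigma$ with Hamiltonian $\sigma$ satisfies
\[
d\Theta(V_\sigma) = \sigma\, d\Theta(R) + \{\sigma,\Theta\}.
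\]
Where $|a|^2 \le \delta^2/2$, this is at least $\beta(\delta^2)(c_0k - O(\sqrt k))$. Where both $|a|^2$ and $|b|^2$ are at least $\delta^2/2$, the first term is positive for large $k$, and the second is non-negative. So $d\Theta(V_\sigma)$ has a positive lower bound on the complement of $A_- \cup K_-$, and $V_\sigma$ vanishes along this link.

Choose $\sigma_0>0$ such that $V_{\sigma_0}$ is tangent to the link. Then $d\Theta(V_{\sigma_0})$ is bounded. For small $\varepsilon>0$, the Reeb field $V_{\sigma + \varepsilon\sigma_0}$ is positively tangent to the link and positively transverse to the level sets of $\Theta$. This proves the claim. Call the page $P_0$.

\emph{Step 4: The genus.} Step~3 with $f = 1$ shows that $A_-$ is itself the binding of a supporting open book, with page $P_A$, say. The self-linking number of a binding is minus the Euler characteristic of the page, so
\[
-\chi(P_0) = -\chi(P_A) + \mathrm{sl}(K_-) + 2\,\mathrm{lk}(A_-,K_-).
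\]
As $P_0$ has one more boundary component than $P_A$, we get $2g(P_0) \ge \mathrm{sl}(K_-) + 2\,\mathrm{lk}(A_-,K_-) - 1$. By \eqref{eq:linking}, $g(P_0) \ge 3$ for large $k$.

\emph{Step 5: Separating $S_0$ from $C$.} On $C \times D$, write $\lambda = u\,d\theta + \lambda_D$, where $Y_- = \{u = u_-\}$. Near a point $(u_i,\theta_i)$ of $S_0 \cap C$, the surface $S_0$ is the graph of a map $D \to C$ with Jacobian greater than $-1$. A logarithmic cutoff makes this map constant near $0$ while preserving the inequality. So we may shrink $D$ and assume that $S_0$ meets the tube in the disks $\{(u_i,\theta_i)\} \times D$, with the $\theta_i$ distinct.

Replace each disk by an annulus $\{\theta = \theta_i,\ u = g_i(r)\}$, where $g_i$ increases from $u_-$ at some $r>0$ to $u_i$ near $\partial D$. The form $\omega$ restricts to $d\lambda_D$ on this annulus. The resulting surface $S_1$ is therefore symplectic. It is connected and disjoint from $C$, and its negative boundary consists of $A_-$ and some small transverse meridians of $K_-$.

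Adding such a meridian is a transverse connected sum with the positive Hopf link, hence a positive stabilization of the open book. So $B_-$, the union of $A_-$, $K_-$, and the meridians, satisfies (2).

For (3), close up $S_0$ by level sets of $\arg s$ in $Y_\pm$. This cycle is dual to the relative Euler class $k[\omega,\lambda]$. Closing up $C$ by two copies of $T$ gives the boundary of $I \times T$. Now $P$ is homologous, relative to $B_-$, to the sum of $P_A$, $T$, and the meridional disks, and the union of $S_1$ with these disks is homologous to $S_0$.
\end{proof}

Let $G$ be a compact connected oriented surface with one boundary component. Give it a Liouville form $\lambda_G$ that agrees with $\lambda_D$ under an identification of boundary collars. Replacing a standard neighborhood $B \times D$ of a framed transverse link in $Y$ by $B \times G$ gives a contact manifold $(Y^\sharp,\xi^\sharp)$. Replacing a standard tube $S \times D$ by $S \times G$ gives a strong cobordism $(X^\sharp,\omega^\sharp)$ from $Y_-^\sharp$ to $Y_+^\sharp$.

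Let $\pi \colon X^\sharp \to X$ be induced by a map $G \to D$ that is the identity near the boundary. It has degree one, so $\pi^*$ is injective on cohomology. Moreover,
\begin{equation}\label{eq:pullback}
\pi^*[\omega,\lambda] = [\omega^\sharp,\lambda^\sharp],
\end{equation}
as the two pairs differ by the coboundary of $\pi^*\lambda_D - \lambda_G$.

\begin{lem}\label{lem:insertion}
Let $B$ be the binding of an open book supporting $\xi$, with the page framing, and suppose that the page has genus at least $3$. If the genus of $G$ is large, then $(Y^\sharp,\xi^\sharp)$ has a connected Liouville filling, however small $D$ is.
\end{lem}

\begin{proof}
Choose the contact form to be standard on a tube around $B$, with $d\alpha$ positive on the pages outside of the tube. Then $\xi^\sharp$ is supported by the spinal open book with the same page $P$ and monodromy, and spine $B \times G$. The mapping class group of $P$ relative to $\partial P$ is perfect~\cite{Ko}, so the monodromy is a product of commutators. Hence this spinal open book is the boundary of a $P$-bundle over $G$. By Lisi, Van Horn-Morris, and Wendl \cite[Section~1]{LVW}, such a bundle is a Stein filling of the contact structure supported by its boundary, and that structure is unique up to isotopy; see also~\cite{BV}.
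\end{proof}

\section{Proofs}\label{sec:proofs}

Assume $(*)$, and let $\Lambda \subset M_0$ be a Legendrian approximation of $K$, with copies $\Lambda_\pm \subset Y_\pm$. For $\fs \in \spinc(X)$, let
\[
F_{\Lambda,\fs} \colon \SFH(-M_{\Lambda_+}) \to \SFH(-M_{\Lambda_-})
\]
be the map induced by the reverse of $X \setminus (I \times N(\Lambda))$, summed over the relative $\spinc$ structures that extend to $\fs$. Set $\delta_\fs = 1$ if $\fs = \ft_\omega$ and $\delta_\fs = 0$ otherwise.

\begin{prop}\label{prop:core}
If the framing of $\Lambda$ is sufficiently negative, then
\[
F_{\Lambda,\fs}\big(\EH(\Lambda_+)\big) = \delta_\fs\, \EH(\Lambda_-) \quad \text{whenever } E(\fs) \le 0.
\]
\end{prop}

\begin{proof}
\emph{Step 1: Cutting the cobordism.} Take $S$ as in Proposition~\ref{prop:surface}. Extend the page framing of $B_-$ to a framing $\nu$ of $S$, and choose a standard tube. Let $S' \subset S$ be the complement of a collar of $B_+$. Write $X = H \cup_{Y'} X'$, where $H$ is the union of $S' \times D$ and a collar of $Y_-$.

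The manifold $Y'$ has an open book with page $P' = P \cup S'$, whose monodromy is that of $Y_-$ extended by the identity. Its binding $B'$ has page framing $\nu$, and $S \cap X'$ consists of annuli joining $B'$ to $B_+$. By Proposition~\ref{prop:surface}(1), $P'$ is obtained from $P$ by attaching 1-handles away from $K_-$. Hence $H$ is diffeomorphic, relative to $Y_-$ and a neighborhood of $C$, to a Weinstein cobordism consisting of 1-handles, whose positive end $\xi'$ is supported by this open book. We will not need $Y'$ to be of contact type in $X$. Note that $\fs$ is determined by $\fs|_{X'}$.

Fix a large $n$, and let $N_+$ be the standard neighborhood of the Legendrian approximation of $B_+$ with framing $\nu - n$. Extend it along the annuli to a product $I \times N_+ \subset X'$ that is vertical along $C$. We may arrange that its lower end is the standard neighborhood of the corresponding approximation of $B'$ in $(Y',\xi')$. The complement $W' = X' \setminus (I \times N_+)$ is a special cobordism from a manifold $M' \subset Y'$ to $M_+' = Y_+ \setminus N_+$. Put
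\[
x_\fs = \sum_{\fu \text{ extending to } \fs|_{X'}} F_{\ol{W'},\fu}\big(\EH(\xi_+|_{M_+'})\big) \in \SFH(-M').
\]
We will show that
\begin{equation}\label{eq:claim}
x_\fs = \delta_\fs\, \EH(\xi'|_{M'}) \quad \text{whenever } E(\fs) \le 0.
\end{equation}
This suffices. Indeed, glue back all components of $I \times N_+$ except the one along $C$, and apply Lemma~\ref{lem:commute}. Then compose with the map of the 1-handles in $H$, which preserves $\EH$ by \cite[Theorem~11.24]{Ju4}.

\emph{Step 2: The elements $x_\fs$ lie in a line.} Let $\Pi \subset \SFH(-M')$ be the one-dimensional summand of Lemma~\ref{lem:fibered}. Since $I \times N_+$ retracts to $N_+$, the structure $\ft_\omega$ determines a relative $\spinc$ structure $\fu_\omega$ on $W'$ that restricts to that of $\xi_+$ on $M_+'$.

The union of $P'$ and the annuli is homotopic to $P \cup S$ relative to $B_+$. So $\langle c_1(\fu_\omega|_{M'},\tau),[P']\rangle$ is the Chern number of $TX$ on $P \cup S$, relative to the trivialization along $B_+$ given by its tangent vector and the framing $\nu - n$. With the framing $\nu$ instead, $P$ contributes $\chi(P)$, because $\xi_-|_P \cong TP$. The symplectic surface $S$ contributes $\chi(S)$, because $\nu$ trivializes its normal bundle. Hence
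\[
\langle c_1(\fu_\omega|_{M'},\tau),[P']\rangle = \chi(P') - n|B'|.
\]

If $\fu = \fu_\omega + e$ contributes to $x_\fs$, then $e$ vanishes on $M_+'$, and its extension by zero to $X'$ is the restriction of $\fs - \ft_\omega$. By Proposition~\ref{prop:surface}(3), $\langle e,[P']\rangle = \langle \fs - \ft_\omega,[\widehat S]\rangle = kE(\fs)$. Therefore
\[
\langle c_1(\fu|_{M'},\tau),[P']\rangle = \chi(P') - n|B'| + 2kE(\fs).
\]
By Lemma~\ref{lem:fibered}, $x_\fs \in \Pi$ whenever $E(\fs) \le 0$.

\emph{Step 3: A functional on this line.} Form $X^\sharp = H^\sharp \cup X'^\sharp$ using a tube around $S$ so thin that its part in $X'$ lies in $I \times N_+$. Then $X'^\sharp \cong W' \cup (I \times N_+^\sharp)$. By Lemma~\ref{lem:insertion}, we can choose $G$ such that $Y_-^\sharp$ has a Liouville filling $Q$. Thus $V = Q \cup X^\sharp$ is a strong filling of $Y_+^\sharp$.

Let $Q' = Q \cup H^\sharp$. Every component of $S'$ has boundary on $B'$, so $\lambda|_S$ extends from a neighborhood of $B_-$ to a primitive of $\omega|_{S'}$. Adding $\lambda_G$, we see that the Liouville form of $Q$ extends over $Q'$.

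Set $\fs^\sharp = \ft_{\omega^\sharp} + \pi^*(\fs - \ft_\omega)$. The structure $\fu_\omega$ extends to $\ft_{\omega^\sharp}$ on $X'^\sharp$, and $\pi^*$ is injective on $H^2(X')$. So $\fu$ extends to $\fs|_{X'}$ if and only if it extends to $\fs^\sharp|_{X'^\sharp}$, and the latter is canonical if and only if $\fs = \ft_\omega$. By excision and \eqref{eq:pullback}, every $\spinc$ structure on $V$ that agrees with $\fs^\sharp$ on $X'^\sharp$ has energy $E(\fs)$.

Let $\Phi^\sharp$ be the map induced by gluing $N_+^\sharp$ to $M'$, and define
\[
\ell = F^+_{\ol{Q'},\,\ft_{\omega^\sharp}} \circ \iota \circ \Phi^\sharp \colon \SFH(-M') \to \HF^+(-S^3).
\]
By Lemma~\ref{lem:commute}, $\Phi^\sharp(x_\fs) = \widehat F_{\ol{X'^\sharp},\,\fs^\sharp}(c(\xi_+^\sharp))$. The composition law gives
\[
\ell(x_\fs) = \sum_\ft F^+_{\ol V,\ft}\big(c^+(\xi_+^\sharp)\big),
\]
where $\ft$ is canonical on $Q'$ and agrees with $\fs^\sharp$ on $X'^\sharp$. By Lemma~\ref{lem:filling}, $\ell(x_\fs) = \delta_\fs \vartheta$ whenever $E(\fs) \le 0$.

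\emph{Step 4: Conclusion.} By Steps 2 and 3, $x_{\ft_\omega}$ is the nonzero element of $\Pi$, and $\ell$ is injective on $\Pi$. Hence $x_\fs = 0$ for all other $\fs$ with $E(\fs) \le 0$.

The Legendrian approximation of $B'$ has rotation number $\mathrm{tb} - \mathrm{sl} = -n|B'| + \chi(P')$, so $\EH(\xi'|_{M'})$ also lies in $\Pi$. It is nonzero, since $(M',\xi')$ embeds in a fillable contact manifold by Lemma~\ref{lem:insertion}, and that manifold has nonzero contact class by Lemma~\ref{lem:filling}. As we work over $\FF_2$, this proves \eqref{eq:claim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\ft$ with $E(\ft) \le 0$. This inequality confines $[\omega,\lambda]$ to a rational closed half-space of $H^2(W,\partial W;\R)$, in which rational points are dense. So, after perturbing $\omega$ in the interior of $W$ and rescaling, we may assume that $[\omega,\lambda]$ is integral. This changes neither $\ft_\omega$ nor the cobordism maps.

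Take $M_0$ and $K$ as in Proposition~\ref{prop:closure} for $M_-$. Then $X = W \cup (I \times M_0)$ satisfies $(*)$. By excision, each $\fs \in \spinc(X)$ with $\fs|_W = \ft$ has energy $E(\ft)$. Choose $\Lambda$ such that Propositions~\ref{prop:closure} and~\ref{prop:core} both apply, and let $\Phi$ denote the maps induced by gluing $M_0 \setminus N(\Lambda)$. By Lemma~\ref{lem:commute},
\[
\Phi\big(F_{\ol W,\ft}(\EH(\xi_+))\big) = \sum_{\fs|_W = \ft} F_{\Lambda,\fs}\big(\EH(\Lambda_+)\big).
\]
By Proposition~\ref{prop:core}, the right-hand side is $\EH(\Lambda_-) = \Phi(\EH(\xi_-))$ if $\ft = \ft_\omega$ and zero otherwise. The result follows, since $\Phi$ is injective on $\SFH(-M_-)$. If $W$ is Liouville, all energies vanish, and we can sum over $\ft$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:concordance} and Corollary~\ref{cor:closed}]
By Lemma~\ref{lem:vertical}, the concordance $L$ has a vertical neighborhood $I \times N(\Lambda_-)$ whose complement $W(L)$ is a Liouville cobordism. Similarly, the path in Corollary~\ref{cor:closed} has a vertical neighborhood $I \times B^3$, and removing it does not change energies. In both cases, apply Theorem~\ref{thm:main} to the complement.
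\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:LOSS}]
Let $S$ have genus $g$, and choose a standard tube. There is a primitive $\lambda_S$ of $\omega|_S$, equal to $\lambda|_S$ near $\partial S$, whose Liouville field is gradient-like for a Morse function $\phi$ with $2g$ saddles and no other critical points. To see this, attach $2g$ thin handles to a collar of $K_-$, extend by a symplectization until the area is that of $S$, and apply Moser's theorem. We can arrange that the core of the $w$-strip is isotopic to a flow line, and that the saddles alternately split and merge the level curves.

Every class in $H^1(S,\partial S;\R)$ is the flux of an area-preserving isotopy fixed near $\partial S$. So we may assume that $\lambda_S - \lambda|_S$ is the differential of a function vanishing near $\partial S$. After changing $\lambda$ by an exact form supported in the interior of $X$, we then have $\lambda = \lambda_S + \lambda_D$ near $S$.

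A neighborhood $H$ of the union of $Y_-$ and the stable manifolds of the saddles is a Weinstein cobordism consisting of 1-handles. Its complement $X'$ is Liouville, and $S \cap X'$ is an annulus of flow lines from a transverse knot $K'$ to $K_+$. This annulus has a vertical neighborhood, and its decoration is a product. So its link cobordism map is a composition of handle maps in the complement of the knot~\cite{Ze, JZ}. Apply Theorem~\ref{thm:main} to the complement of a vertical neighborhood of a Legendrian approximation. By Lemma~\ref{lem:psi}, the map of $X'$ takes $\fT^\circ(K_+)$ to $\fT^\circ(K')$.

For $H$, we use \cite[Theorem~1.2]{JMZ}: the reverse of an ascending surface with positive critical points in a Weinstein cobordism preserves $\fT^\circ$ if its decoration is $\mathbf w$-anti-arboreal. Near each saddle, take the Morse function of $H$ to be $\phi + r^2$, and move $S$ to a nearby parallel copy $S \times \{\mathrm{pt}\}$. The surface now misses the critical points of $H$. Its level curves are positively transverse, and its oriented tangent plane at each saddle is the contact plane. So it is ascending with positive critical points.

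To obtain the decoration, follow the core of the $w$-strip downwards. Just above each saddle that splits the level curve, add a descending branch leading to the component that the core misses. End this branch just below the next saddle. The result is a tree that meets every level curve and only branches or terminates as $\phi$ decreases. Its neighborhood gives a $\mathbf w$-anti-arboreal decoration isotopic to the given one. Hence the map of $H$ takes $\fT^\circ(K')$ to $\fT^\circ(K_-)$, and the first claim follows by composing the two maps.

Finally, let $L$ be a connected oriented Lagrangian cobordism. Choose a Liouville form $\mu$ on $L$ that equals $e^t d\theta$ near both ends. In a Weinstein neighborhood of $L$, the graph of a small multiple of $\mu$ is a symplectic cobordism between the positive transverse push-offs of the ends; compare~\cite{CGHS}. It is smoothly isotopic to $L$, and $\fT^\circ$ of the push-off of $\Lambda_\pm$ is $\fL^\circ(\Lambda_\pm)$. So the second claim follows from the first.
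\end{proof}

\end{document}
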